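\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}
\setlist[enumerate]{leftmargin=2.4em,itemsep=3pt,topsep=4pt}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\A}{\mathbb A}\newcommand{\Gm}{\mathbb G_m}\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}
\newcommand{\DM}{\mathrm{DM}}\newcommand{\SH}{\mathrm{SH}}
\newcommand{\CH}{\operatorname{CH}}\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}\newcommand{\Pic}{\operatorname{Pic}}
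\newcommand{\KM}{\mathbf K^{M}}\newcommand{\KMW}{\mathbf K^{MW}}
\newcommand{\Nis}{\mathrm{Nis}}\newcommand{\pr}{\mathrm{pr}}
\newcommand{\git}{/\!\!/}\newcommand{\cF}{\mathcal F}\newcommand{\cO}{\mathcal O}
\newcommand{\BL}{\textup{(B)}}

\title{Algebraic vector bundles on contractible varieties with torus actions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We answer the generalized Serre question affirmatively, in every dimension, for
contractible smooth affine complex varieties with a torus action whose quotient
has dimension at most two. Granting Bloch's conjecture for surfaces of geometric
genus zero, the quotient may have dimension three when the variety is stably
rational. This covers every rational contractible affine fourfold with a
nontrivial $\mathbb G_m$-action. The proof combines Smith theory with Gysin
triangles of motives and the Beilinson--Lichtenbaum theorem. It shows that these
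varieties become $\mathbb A^1$-contractible after two $\mathbb P^1$-suspensions,
as conjectured by Asok and {\O}stv{\ae}r. We also give a rational, simply
connected, $\mathbb Z[1/2]$-acyclic affine fourfold with a $\mathbb G_m$-action
that carries a topologically trivial vector bundle which is not stably trivial.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Topological vector bundles on a contractible space are trivial. The generalized
Serre question asks whether the same is true of algebraic vector bundles on a
smooth affine complex variety $X$ for which $X(\C)$ is contractible
\cite[\S8]{Zai}, \cite[Question~6]{AO}. Asok and {\O}stv{\ae}r conjecture, in a
similar spirit, that some $\PP^1$-suspension of $X$ is $\A^1$-contractible, and
they expect the second suspension to suffice \cite[Conjecture~5.3.11]{AO}.

Affirmative results which do not depend on a particular construction of $X$ have
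been confined to small dimension. Asok showed that a contractible surface has the
motive of a point \cite{Asok}. Liu--Roy proved that vector bundles are trivial on
rational contractible affine threefolds, and more generally when a
compactification has $\CH_0=\Z$ \cite{LR}. Beyond this, the known cases come from
explicit equations, affine modifications and cyclic covers
\cite{HKO,DPO,SyedCyc}. The question also motivates the work of Liu--Liu
\cite{LL} on cluster varieties, which are not contractible.

Many contractible varieties carry a torus action. The Koras--Russell threefolds
arose in this way, and so do hyperbolic modifications and their equivariant cyclic
covers; see \cite{Zai}. We show that in the presence of a torus $T$, the dimension
that matters is that of the quotient $X\git T=\Spec\cO(X)^T$. For
three-dimensional quotients we need the following case of Bloch's conjecture.
\begin{description}
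\item[\BL] If $S$ is a smooth projective complex surface with $p_g(S)=0$, the
Albanese map is injective on the degree-zero part of $\CH_0(S)$.
\end{description}
This is classical for surfaces not of general type \cite{BKL}. A proof in general
has been announced in \cite{OAI}; we keep it as an explicit hypothesis.

\begin{maintheorem}\label{thm:main}
Let $X$ be a smooth affine complex variety such that $X(\C)$ has the integral
homology of a point, and let a torus $T$ act on $X$. Suppose that one of the
following holds:
\begin{enumerate}
\item $\dim X\git T\le2$;
\item $\dim X\git T=3$, the variety $X$ is stably rational, and \BL\ is true.
\end{enumerate}
Then every algebraic vector bundle on $X$ is trivial. Moreover $M(X)\simeq\Z$,
and $\Sigma^2_{\PP^1}(X,x)$ is $\A^1$-contractible for every $x\in X(\C)$.
\end{maintheorem}

There is no bound on $\dim X$ and no assumption on the type of the action. The
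dimension of $X\git T$ is at most the complexity of the action, that is, the
codimension of a general orbit. Thus the first case includes all contractible
smooth affine $T$-varieties of complexity at most two. The second case includes
every rational contractible smooth affine fourfold with a nontrivial
$\Gm$-action. Stable rationality can be weakened to universal triviality of
$\CH_0$ on a smooth compactification. The theorem does not settle the generalized
Serre question as a whole: for a variety with no torus action, it applies only up
to dimension three.

The proof is carried out at one prime $\ell$ at a time. Smith theory makes the
fixed loci of $\ell$-subgroups of $T$ acyclic, so they are covered by induction.
Relative to their union, the motive of $X$ is built from that of $X\git T$ by a
tower of Gysin triangles. The quotient is usually singular, and singular acyclic
varieties satisfy no evident motivic vanishing. The main point is that two
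vanishing ranges of the smooth variety $X$, one from Chow groups and one from the
Beilinson--Lichtenbaum theorem, both descend along this tower. In weights at most
two they leave no gap. In weight three a single group remains, and it is
controlled by zero-cycles.

To return to vector bundles we prove a statement which involves no group action:
on a smooth affine complex variety of any dimension with the motive of a point,
every vector bundle is trivial (Theorem~\ref{thm:bundles}).

\subsection{A topologically trivial vector bundle}
One might hope that algebraic and topological vector bundles simply agree on
rational fourfolds with a $\Gm$-action. They do not, even when the homology is as
small as it can be without vanishing. Let $N_s(x_0,\ldots,x_3)$ be the norm of
$x_0+x_1\tau+x_2\tau^2+x_3\tau^3$ from $\C[s,\tau]/(\tau^4-s)$ to $\C[s]$, and put
\begin{equation}\label{eq:fourfold}
 X_4=\{x_0=s\,N_s(x_0,x_1,x_2,x_3)\}\subset\A^5 .
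\end{equation}

\begin{maintheorem}\label{thm:example}
The fourfold $X_4$ is smooth, rational and simply connected, and it has a
nontrivial $\Gm$-action. Its reduced integral homology is $\Z/2$, placed in degree
three. It carries an algebraic vector bundle which is topologically trivial but
not stably trivial.
\end{maintheorem}

\subsection{Motivic methods and earlier work}
The induction over fixed loci follows the classical use of Smith theory for torus
actions \cite{Bredon}. Acyclicity of quotients of acyclic affine varieties is a
theorem of Kraft--Petrie--Randall \cite{KPR}; the case we need is reproved along
the way. The homotopy argument in Lemma~\ref{lem:support} is Springer's
contraction argument \cite{Springer}. Hoyois--Krishna--{\O}stv{\ae}r used group
actions and cyclic covers to prove stable contractibility of the Koras--Russell
threefolds of the first and second kinds \cite{HKO}.

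Theorem~\ref{thm:bundles} was known up to dimension four, the last case being due
to Syed \cite[Corollary~3.21]{SyedRank}. The general case rests on results of
Bachmann and Bachmann--Yakerson \cite{BaCons,BY}. As in \cite{LL}, we bound the
cohomology of all strictly $\A^1$-invariant sheaves and then use obstruction
theory. With $T$ trivial, Corollary~\ref{cor:threefolds} answers, under \BL, the
question of Liu--Roy whether an $\A^1$-connected contractible affine threefold has
trivial motive \cite[Introduction]{LR}.

The use of an anisotropic form at infinity in Theorem~\ref{thm:example} goes back
to Mohan Kumar \cite{MK}. The parity of Euler characteristics which detects the
bundle is in the spirit of Esnault--Levine--Wittenberg \cite{ELW}.

Section~\ref{sec:quotients} constructs the Gysin tower, and
Section~\ref{sec:small} treats motives in dimension at most three.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:triviality} and
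Theorem~\ref{thm:example} in Section~\ref{sec:fourfold}.

\subsection{Conventions}
Varieties are reduced, separated and of finite type over $\C$. Until
Section~\ref{subsec:bundles} we fix a prime $\ell$ and put $\Lambda=\Z_{(\ell)}$.
We write $\DM(S)$ for the category of cdh-motives over $S$ with coefficients in
$\Lambda$. It has the six operations, which preserve constructibility, and it
satisfies localization and cdh descent \cite{CD}. Over a field it is Voevodsky's
category \cite{VSF}.

Let $a\colon Z\to\Spec\C$ be a variety, and let $Z'\subset Z$ be closed, with open
complement $u$. We put
\[
 h(Z)=a_*\Lambda,\qquad h(Z,Z')=a_*u_!\Lambda .
\]
Thus $h(Z)$ is dual to $M(Z)$, and $h(Z,Z')$ is the fiber of $h(Z)\to h(Z')$. The
letter $L$ always denotes a finitely generated extension of $\C$. For
$N\in\DM(\C)$ we set
\[
 H^{p,q}_L(N)=\Hom_{\DM(L)}(\Lambda,N_L(q)[p]).
\]
For $N=h(Z,Z')$ this is relative motivic cohomology over $L$, and it vanishes for
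$q<0$. The Betti realization $R_B$ sends $h(Z,Z')$ to the singular cochains of
$(Z(\C),Z'(\C))$. We call $Z$ \emph{$\ell$-acyclic} if $Z(\C)$ has the
$\F_\ell$-homology, or equivalently the $\Lambda$-homology, of a point.

A smooth projective connected variety $P$ is \emph{$\CH_0$-trivial} if the degree
$\CH_0(P_L)\to\Z$ is bijective for every $L$. This property is a stable birational
invariant. We apply the term to any irreducible variety with such a projective
model.

\section{Torus quotients and Gysin triangles}\label{sec:quotients}
In this section $X$ is a smooth connected affine variety with an action of a torus
$T$ of dimension $r$, and $\pi\colon X\to Y=X\git T$ is the quotient map. The
variety $Y$ is normal. The image of a closed $T$-stable subvariety $Z$ is the
closed subvariety $Z\git T$, and $\pi(Z\cap Z')=\pi(Z)\cap\pi(Z')$ for two such
subvarieties.

Only finitely many subgroups occur as stabilizers. For such a subgroup $H$, let
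$Y_H\subset Y$ be the locus over which the closed orbit has stabilizer $H$. These
loci are locally closed and partition $Y$.

\subsection{The local model}
For a torus, Luna's slices exist in the Zariski topology. We need this form of
the result, since motives do not satisfy \'etale descent.

\begin{lemma}\label{lem:slice}
Let $y\in Y_H(\C)$. There are a representation $V$ of $T$, an affine open
neighborhood $Y'$ of $y$, and an \'etale morphism $Y'\to Y_0=X_0\git T$, where
$X_0=T/H\times V$, such that
\[
 \pi^{-1}(Y')\cong Y'\times_{Y_0}X_0
\]
equivariantly over $Y'$. The stratum $Y_H\cap Y'$ is the inverse image of the
closed subvariety $Z_0\subset Y_0$ which is the image of $X_0^H=T/H\times V^H$.
\end{lemma}
\begin{proof}
Choose $x$ in the closed orbit over $y$. Each character of $T/H\cong Tx$ extends
to a semi-invariant function on $X$. Extend a basis of the characters to functions
$g_i$, and their inverses to functions $g_i'$. The products $g_ig_i'$ are invariant
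and nonzero at $x$. After inverting them we obtain an equivariant map $g$ to $T/H$.

Next choose semi-invariant functions $f_j$ which vanish on $Tx$ and whose
differentials form a basis of the conormal space at $x$. They define an
equivariant map $f$ to a representation $V$. The map $(g,f)$ is \'etale at $x$ and
takes $Tx$ isomorphically to the closed orbit $T/H\times\{0\}$. Luna's fundamental
lemma \cite[Section~II]{Luna} now gives $Y'$ and the cartesian square. The square
preserves stabilizers. Since all stabilizers in $X_0$ are contained in $H$, the
last assertion follows.
\end{proof}

Since $Y_0=V\git H$, the variety $Y$ is \'etale locally toric. In particular it has
only cyclic quotient singularities when it is a surface. The lemma also gives the
following consequence.

\begin{corollary}\label{cor:CH0}
If $X$ is $\CH_0$-trivial, then so is $Y$.
\end{corollary}
\begin{proof}
Let $Y_H$ be the dense stratum. By Lemma~\ref{lem:slice}, the union of the closed
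orbits over $Y_H$ is a torsor under the split torus $T/H$. Hence $\pi$ has a
section over a dense open subset $U$. Choose smooth projective models with a
morphism $\overline X\to\overline Y$. After shrinking $U$, the section lifts to
$\overline X$. Zero-cycles on $\overline Y_L$ can be moved into $U_L$, so
$\CH_0(\overline X_L)\to\CH_0(\overline Y_L)$ is surjective. This map preserves
degrees.
\end{proof}

\subsection{The tower}
Let $X^s$ be the set of points whose stabilizer contains an element of order
$\ell$. It is the union of the fixed loci $X^A$ of the nontrivial subgroups $A$ of
the finite group $T[\ell]$, so it is closed and $T$-stable. Put
\[
 Y^s=\pi(X^s),\qquad Y^\circ=Y\setminus Y^s,\qquad X^\circ=\pi^{-1}(Y^\circ).
\]
Let $u\colon X\setminus X^s\to X$ be the inclusion, and set
$\cF=\pi_*u_!\Lambda\in\DM(Y)$. In general $X^s$ is smaller than $\pi^{-1}(Y^s)$.
The next lemma says that the difference does not contribute.

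\begin{lemma}\label{lem:support}
The restriction of $\cF$ to $Y^s$ is zero.
\end{lemma}
\begin{proof}
The subvariety $Y^s$ is the union of the strata $Y_H$ for which $H$ contains an
element of order $\ell$. By localization it is enough to show that $\cF$ vanishes
on each of them, and this can be checked Zariski locally. By
Lemma~\ref{lem:slice} and smooth base change, we may assume that $X=X_0$. We must
then show that $\cF|_{Z_0}=0$.

Write $V=V^H\oplus W$ as a representation of $T$. Scaling $W$ defines a
$T$-equivariant morphism $\mu\colon\A^1\times X\to X$, which induces
$m\colon\A^1\times Y\to Y$. By equivariance, $\mu$ is a map of pairs
\[
 (\A^1\times X,\ \A^1\times X^s)\longrightarrow(X,X^s).
\]
Pullback along $\mu$, followed by smooth base change, therefore gives a morphism
$\varphi\colon m^*\cF\to\pr^*\cF$ on $\A^1\times Y$.

On $\A^1\times Z_0$ the map $m$ is the projection. Thus $\varphi$ restricts to an
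endomorphism of $\pr^*(\cF|_{Z_0})$. The functor $\pr^*$ is fully faithful, so the
restrictions of this endomorphism to $0$ and $1$ agree. At $1$ it is the identity.
At $0$ it is induced by $\mu(0,-)$, whose image lies in $X^H\subset X^s$. This map
of pairs factors through $(X^s,X^s)$, and so induces zero. Hence $\cF|_{Z_0}=0$.
\end{proof}

\begin{lemma}\label{lem:torsor}
There is a torsor $\rho\colon P\to Y^\circ$ under $\Gm^r$ with
$\cF|_{Y^\circ}\simeq\rho_*\Lambda$.
\end{lemma}
\begin{proof}
Write $\pi^\circ\colon X^\circ\to Y^\circ$, so that
$\cF|_{Y^\circ}=\pi^\circ_*\Lambda$. All stabilizers on $X^\circ$ are finite of
order prime to $\ell$. They therefore lie in $\Gamma=T[n]$ for some $n$ prime to
$\ell$. Let $q\colon X^\circ\to P=X^\circ/\Gamma$ be the quotient. In a local model
with $H\subset\Gamma$ we have $X_0\cong T\times^HV$, and hence
$X_0/\Gamma\cong T/\Gamma\times V/H$. Thus $\rho\colon P\to Y^\circ$ is a torsor
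under $T/\Gamma\cong\Gm^r$.

Since $n$ is invertible in $\Lambda$, averaging over $\Gamma$ is an idempotent on
$q_*\Lambda$. We claim that $\Lambda_P$ maps isomorphically to its image. By proper
base change and localization, we may restrict to the image of the locus with a
given stabilizer $H$. There $q$ is a $\Gamma/H$-torsor, up to nilpotents, and the
transfer divided by $|\Gamma/H|$ gives the inverse.

It remains to show that $\Gamma$ acts trivially on
$\pi^\circ_*\Lambda=\rho_*q_*\Lambda$. The action of $T$ gives a morphism
$\pi^\circ_*\Lambda\to\pi^\circ_*\Lambda\otimes h(T)$. An element $\gamma\in T(\C)$
acts by this morphism followed by $\gamma^*\colon h(T)\to\Lambda$. Now $h(T)$ is a
tensor power of $h(\Gm)=\Lambda\oplus\Lambda(-1)[-1]$. For $c\in\C^\times$, the
second component of $c^*$ is the class of $c$ in $\C^\times\otimes\Lambda$, which
is zero when $c^n=1$. Hence $\gamma^*=1^*$ for $\gamma\in\Gamma$, as required.
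\end{proof}

\begin{proposition}\label{prop:tower}
There are constructible motives
$N_0=h(Y,Y^s),\,N_1,\ldots,N_r\simeq h(X,X^s)$ and distinguished triangles
\begin{equation}\label{eq:gysin}
 N_i(-1)[-2]\longrightarrow N_i\longrightarrow N_{i+1}\qquad(0\le i<r).
\end{equation}
Moreover $H^{p,q}_L(N_i)=0$ for $q<0$.
\end{proposition}
\begin{proof}
Let $j\colon Y^\circ\to Y$ be the inclusion and $a$ the structure map of $Y$. The
two lemmas give $\cF\simeq j_!\rho_*\Lambda$. Factor $\rho$ as a tower of
$\Gm$-torsors $P=P_r\to\cdots\to P_0=Y^\circ$, with projections
$\rho_i\colon P_i\to Y^\circ$. Each $P_{i+1}$ is the complement of the zero section
in a line bundle over $P_i$. Localization, relative purity and homotopy invariance
give triangles
\[
 \rho_{i*}\Lambda(-1)[-2]\longrightarrow\rho_{i*}\Lambda
 \longrightarrow\rho_{i+1,*}\Lambda .
\]
Put $N_i=a_*j_!\rho_{i*}\Lambda$. Then $N_0=h(Y,Y^s)$ and
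$N_r\simeq a_*\cF=h(X,X^s)$. The vanishing in negative weights holds for $N_0$, and
the triangles carry it to the other $N_i$.
\end{proof}

\section{Acyclic motives in dimension at most three}\label{sec:small}
\subsection{Two vanishing ranges}
Call a constructible motive $N\in\DM(\C)$ \emph{admissible} if it has the following
three properties, for all $L$:
\begin{enumerate}[label=\textup{(\alph*)}]
\item $R_BN=0$;
\item $H^{p,q}_L(N)=0$ for $p>2q$;
\item $H^{p,q}_L(N/\ell)=0$ for $p\le q+1$.
\end{enumerate}

\begin{lemma}\label{lem:smooth}
If $X$ is smooth and $\ell$-acyclic and $x\in X(\C)$, then $h(X,x)$ is admissible.
\end{lemma}
\begin{proof}
Property (a) is the hypothesis. Property (b) holds because $h(X,x)$ is a summand
of $h(X)$ and $X$ is smooth. For $p\le q+1$, the Beilinson--Lichtenbaum theorem
\cite[Theorem~6.17]{Voe} embeds $H^{p,q}(X_L,\Z/\ell)$ in
$H^p_{\text{\'et}}(X_L,\mu_\ell^{\otimes q})$, compatibly with the splitting given
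by $x$. By comparison with singular cohomology and invariance under extension of
algebraically closed fields, $X_{\overline L}$ has the \'etale $\F_\ell$-cohomology
of a point. The Hochschild--Serre spectral sequence then shows that the reduced
\'etale cohomology of $X_L$ vanishes. This proves (c).
\end{proof}

\begin{lemma}\label{lem:descent}
Let $N(-1)[-2]\to N\to N'$ be a distinguished triangle of constructible motives,
with $H^{p,q}_L(N)=0$ for $q<0$. If $N'$ is admissible, then so is $N$.
\end{lemma}
\begin{proof}
The complex $R_BN$ is bounded and is isomorphic to its shift by two, so it is zero.
For (b) and (c) we use the exact sequence
\[
 H^{p-2,q-1}_L(N)\longrightarrow H^{p,q}_L(N)\longrightarrow H^{p,q}_L(N')
\]
and its analogue modulo $\ell$. Each of the ranges $p>2q$ and $p\le q+1$ is
preserved by $(p,q)\mapsto(p-2,q-1)$. Induction on $q$, starting from negative
weights, gives the result.
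\end{proof}

\subsection{Vanishing of admissible motives}
For the rest of this section, $Y$ is a normal irreducible affine variety of
dimension $d\le3$, $y\in Y(\C)$, and $N=h(Y,y)$. Let $S$ be the singular locus of
$Y$, so that $\dim S\le1$. Choose a resolution $\widetilde Y\to Y$ which is an
isomorphism over $Y\setminus S$, and let $E$ be the inverse image of $S$. Choose a
smooth projective compactification $\overline Y=\widetilde Y\cup D$. We may arrange
that $D\cup\overline E$ is a simple normal crossings divisor. Write $D_i$ and
$\overline E_j$ for the components of $D$ and $\overline E$. By cdh descent there is
a triangle
\begin{equation}\label{eq:cdh}
 h(Y)\longrightarrow h(\widetilde Y)\oplus h(S)\longrightarrow h(E).
\end{equation}

\begin{lemma}\label{lem:torsion}
Suppose that $R_BN=0$ and that $Y$ is $\CH_0$-trivial. If $d=3$, assume \BL. Then
$N$ is killed by a power of $\ell$.
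\end{lemma}
\begin{proof}
Since $N$ is compact, it suffices to prove $N\otimes\Q=0$. We use two known
results. First, a smooth projective variety of dimension at most three with
representable $\CH_0$ has a rational Chow motive of abelian type \cite{GG}. Second,
the Betti realization is conservative on the triangulated category generated by
such motives \cite[Section~1]{Wil}.

By \eqref{eq:cdh}, localization and descent for closed covers, $h(Y)$ lies in the
triangulated category generated by Tate twists of the motives of $\overline Y$, of
the $D_i$ and $\overline E_j$, and of smooth projective curves and points. The
motive of $\overline Y$ is of abelian type because $\CH_0(\overline Y)=\Z$. This
finishes the proof when $d\le2$.

Let $d=3$. In view of \BL, it is enough to show that the surfaces $D_i$ and
$\overline E_j$ have $p_g=0$. Consider the polynomial
\[
 e(Z)=\sum_{k,a,b}(-1)^kh^{a,b}\bigl(H^k(Z(\C),\Q)\bigr)u^av^b .
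\]
We have $1=e(Y)=e(\widetilde Y)+e(S)-e(E)$. Also
$h^{3,1}(\overline Y)=h^{2,0}(\overline Y)=0$, since $\CH_0(\overline Y)=\Z$.

The difference $e(\widetilde Y)-e(\overline Y)$ is $-uv\sum_ie(D_i)$ plus a multiple
of $u^2v^2$. The polynomial $e(S)$ has degree at most one in each variable. The
polynomial $e(E)$ has degree at most two in each variable, and its coefficient of
$u^2$ is $\sum_jp_g(\overline E_j)$. It follows that the coefficients of $u^2$ and
$u^3v$ in $e(Y)$ are
\[
 -\sum_jp_g(\overline E_j)\qquad\text{and}\qquad-\sum_ip_g(D_i).
\]
Both are zero, so all these geometric genera vanish.
\end{proof}

\begin{theorem}\label{thm:small}
Suppose that $N=h(Y,y)$ is admissible and that $Y$ is $\CH_0$-trivial. If $d=3$,
assume \BL. Then $N=0$.
\end{theorem}
\begin{proof}
By Lemma~\ref{lem:torsion}, every group $H^{p,q}_L(N)$ is killed by a power of
$\ell$. Its $\ell$-torsion is a quotient of $H^{p-1,q}_L(N/\ell)$. Property (c)
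therefore gives $H^{p,q}_L(N)=0$ for $p\le q+2$. Together with (b), this yields
\begin{equation}\label{eq:low-weights}
 H^{p,q}_L(N)=0\quad(q\le2,\ p\in\Z),\qquad H^{p,3}_L(N)=0\quad(p\ne6).
\end{equation}

If $\dim Z\le c$, then $h(Z)(c)$ is effective. Indeed, by resolution and
localization, $h(Z)$ is built from motives $h(P)(-k)$ with $P$ smooth projective
and $\dim P+k\le c$, and $h(P)(\dim P)$ is a shift of $M(P)$. Recall also that an
effective motive is a complex whose homology sheaves are homotopy invariant sheaves
with transfers. Such a sheaf is zero if it vanishes on all fields $L$ \cite{VSF}.
When $N(c)[2c]$ is effective, its $n$th homology sheaf has value $H^{2c-n,c}_L(N)$
on $L$. If $d\le2$, we take $c=2$, and \eqref{eq:low-weights} gives $N=0$.

Suppose now that $d=3$, and put $K=N(3)[6]$. By \eqref{eq:low-weights}, the
effective motive $K$ is a single sheaf in degree zero. By the cancellation theorem,
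the effective internal Hom from $\Lambda(1)$ to $K$ has homology sheaves with values
$H^{*,2}_L(N)=0$. Consequently
\begin{equation}\label{eq:birational}
 \Hom(M(1),K)=0\qquad\text{for every effective motive }M.
\end{equation}
The cone of $h(Y)(3)[6]\to h(\widetilde Y)(3)[6]$ is, by \eqref{eq:cdh}, the cone of
$h(S)(3)[6]\to h(E)(3)[6]$. Since $S$ and $E$ have dimension at most two, it has the
form $M(1)$ with $M$ effective. By \eqref{eq:birational}, the split projection
$h(Y)(3)[6]\to K$ therefore factors through $h(\widetilde Y)(3)[6]$.

As $\widetilde Y$ is a smooth threefold, the homology sheaves of
$h(\widetilde Y)(3)[6]$ vanish in negative degrees, and the one in degree zero has
value $\CH_0(\widetilde Y_L)\otimes\Lambda$ on $L$. The boundary $D$ is nonempty
because $Y$ is affine. Any complex point of $D$ generates $\CH_0(\overline Y_L)$, so
$\CH_0(\widetilde Y_L)=0$. Thus $h(\widetilde Y)(3)[6]$ has homology only in
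positive degrees, and every map from it to $K$ is zero. The split projection onto
$K$ is then zero, and so $K=0$.
\end{proof}

\begin{remark}\label{rem:bloch}
Hypothesis \BL\ was used only for the surfaces $D_i$ and $\overline E_j$. By
\cite{BKL}, it can be dropped whenever none of them is of general type.
\end{remark}

\section{Triviality by induction on fixed loci}\label{sec:triviality}
\subsection{The motive}
We first prove the motivic assertion, in a form which needs acyclicity at only one
prime.

\begin{theorem}\label{thm:motive}
Let $X$ be an $\ell$-acyclic smooth affine variety with an action of a torus $T$,
and put $Y=X\git T$. Suppose either that $\dim Y\le2$, or that $\dim Y=3$, that $Y$
is $\CH_0$-trivial, and that \BL\ holds. Then $h(X)\simeq\Lambda\simeq h(Y)$.
\end{theorem}
\begin{proof}
We use induction on $\dim X$, and we may assume that $T$ acts faithfully. Our first
goal is to find $x\in X(\C)$ such that $h(Y,y)$ is admissible, where $y=\pi(x)$. If
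$T$ is trivial, this is Lemma~\ref{lem:smooth}.

Suppose that $T$ is nontrivial, and let $A\subset T[\ell]$ be a nontrivial subgroup.
The fixed locus $X^A$ is smooth, affine and $T$-stable. It is $\ell$-acyclic by
Smith theory \cite[Chapter~III]{Bredon}, hence nonempty and connected. Its dimension
is smaller than that of $X$. Its quotient $Y^A=X^A\git T$ is an irreducible closed
subvariety of $Y$, so either $Y^A=Y$ or $\dim Y^A\le2$. In both cases the induction
hypothesis applies to $X^A$.

Choose $x\in X^{T[\ell]}(\C)$ and put $y=\pi(x)$. We have shown that
$h(X^A,x)=h(Y^A,y)=0$ for every nontrivial $A$. Moreover
\[
 X^A\cap X^B=X^{AB},\qquad Y^A\cap Y^B=Y^{AB}.
\]
Descent for the closed covers $X^s=\bigcup X^A$ and $Y^s=\bigcup Y^A$ gives
$h(X^s,x)=h(Y^s,y)=0$. The two ends of the tower in
Proposition~\ref{prop:tower} are therefore
\[
 N_0\simeq h(Y,y),\qquad N_r\simeq h(X,x).
\]
The motive $N_r$ is admissible by Lemma~\ref{lem:smooth}. Applying
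Lemma~\ref{lem:descent} to the triangles \eqref{eq:gysin}, in descending order, we
find that $h(Y,y)$ is admissible.

In particular $Y$ is $\Q$-acyclic. If $\dim Y\le1$, it is a point or $\A^1$. If
$\dim Y=2$, it is a $\Q$-acyclic normal surface with quotient singularities, and
every such surface is rational by the theorem of Gurjar, Pradeep and Shastri
\cite{GPS}. Thus $Y$ is $\CH_0$-trivial in all cases, and
Theorem~\ref{thm:small} gives $h(Y,y)=0$. If $T$ is trivial, we are done. Otherwise
the triangles \eqref{eq:gysin}, now in ascending order, give $h(X,x)=0$.
\end{proof}

\subsection{Vector bundles on varieties with trivial motive}\label{subsec:bundles}
From now on motives have integral coefficients.

\begin{theorem}\label{thm:bundles}
Let $X$ be a smooth complex variety for which $M(X)\to\Z$ is an isomorphism, and let
$x\in X(\C)$. Then $\Sigma^2_{\PP^1}(X,x)$ is $\A^1$-contractible, and
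$H^i_{\Nis}(X,\mathbf M)=0$ for every strictly $\A^1$-invariant sheaf $\mathbf M$ and
every $i\ge3$. If $X$ is affine, every algebraic vector bundle on $X$ is trivial.
\end{theorem}
\begin{proof}
Over a perfect field of finite $2$-cohomological dimension, a compact motivic
spectrum with zero motive is zero \cite{BaCons}. Hence $\Sigma^\infty(X,x)=0$ in
$\SH(\C)$. In characteristic zero, $\PP^1$-stabilization is conservative on
$\A^1$-simply connected spaces in the subcategory generated under colimits by
$\Gm$-suspensions \cite[Theorem~1.3]{BaZero}. This applies to
$\Sigma^2_{\PP^1}(X,x)$ and proves the first assertion.

A homotopy module $\mathbf N_*$ is an object of the heart of $\SH(\C)$, and it
represents Nisnevich cohomology with coefficients in its components. The vanishing
of $\Sigma^\infty(X,x)$ thus gives
\begin{equation}\label{eq:modules}
 H^i_{\Nis}(X,\mathbf N_n)=0\qquad(i>0,\ n\in\Z).
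\end{equation}
Now let $\mathbf M$ be any strictly $\A^1$-invariant sheaf. In characteristic zero,
its second contraction $\mathbf M_{-2}$, with its Grothendieck--Witt action and
transfers, is the component $\mathbf N_{-2}$ of a homotopy module
\cite[Theorem~5.19]{BY}. The terms and differentials of the Rost--Schmid complex in
degrees at least two depend only on these data \cite[Corollary~5.44]{Morel}; see
also \cite[Section~2.2]{BaZero}. So $\mathbf M$ and $\mathbf N_0$ have the same
cohomology on $X$ in degrees $i\ge3$, and \eqref{eq:modules} proves the second
assertion.

Suppose that $X$ is affine. Since $\Pic(X)=0$, line bundles are trivial, and every
bundle of rank $r\ge2$ comes from an $SL_r$-torsor. Such torsors are classified by
$[X,BSL_r]_{\A^1}$ \cite{AHW}. The space $BSL_r$ is $\A^1$-simply connected. Its
second homotopy sheaf is $\KMW_2$ for $r=2$ and $\KM_2$ for $r\ge3$
\cite[Chapter~7]{Morel}. Both are components of homotopy modules, so
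\eqref{eq:modules} and the second assertion give
\[
 H^i_{\Nis}\bigl(X,\pi_i^{\A^1}(BSL_r)\bigr)=0\qquad(i\ge2).
\]
The Postnikov tower of $BSL_r$ consists of principal fibrations. By the displayed
vanishing, a map from $X$ to one stage has at most one lift to the next, up to
homotopy. Only finitely many stages matter, because $X$ has finite dimension. Hence
$[X,BSL_r]_{\A^1}$ has a single element.
\end{proof}

Let $X$ and $T$ be as in Theorem~\ref{thm:main}. In the second case $X$ is
$\CH_0$-trivial, and so is $X\git T$ by Corollary~\ref{cor:CH0}.
Theorem~\ref{thm:motive} therefore applies at every prime. The reduced motive of $X$
is compact and vanishes after localization at each prime, so it is zero.
Theorem~\ref{thm:bundles} supplies the remaining assertions. This proves
Theorem~\ref{thm:main}, and the proof uses stable rationality only through
$\CH_0$-triviality.

\subsection{Further consequences}
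We record the cases of small dimension.

\begin{corollary}\label{cor:fourfolds}
Let $X$ be a contractible smooth affine complex fourfold. Suppose either that a
two-dimensional torus acts faithfully on $X$, or that \BL\ holds and $X$ is stably
rational with a nontrivial $\Gm$-action. Then every algebraic vector bundle on $X$
is trivial.
\end{corollary}
\begin{proof}
The quotient has dimension at most two in the first case and at most three in the
second.
\end{proof}

\begin{corollary}\label{cor:threefolds}
Let $X$ be a contractible smooth affine complex threefold. Suppose either that $X$
has a nontrivial $\Gm$-action, or that \BL\ holds and $X$ is stably rational or
$\A^1$-connected. Then $M(X)\simeq\Z$, and $\Sigma^2_{\PP^1}X$ is
$\A^1$-contractible.
\end{corollary}
\begin{proof}
In the first case the quotient has dimension at most two. In the second case we take
$T$ trivial, and it remains to see that an $\A^1$-connected $X$ is $\CH_0$-trivial.
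Let $\overline X$ be a smooth compactification. The natural map from $X$ to the
zeroth Suslin homology sheaf of $\overline X$ factors through $\pi_0^{\A^1}(X)$.
Hence the generic point and a complex point have the same class in
$\CH_0(\overline X_{\C(X)})$. This is a decomposition of the diagonal, which is
equivalent to $\CH_0$-triviality.
\end{proof}

\section{A four-dimensional example}\label{sec:fourfold}
We turn to the hypersurface $X_4$ of \eqref{eq:fourfold}. If $\tau$ has weight three,
then $N_s$ is homogeneous for the action
\[
 \lambda\cdot(s,x_0,x_1,x_2,x_3)
 =(\lambda^{12}s,\ \lambda^{-4}x_0,\ \lambda^{-7}x_1,\ \lambda^{-10}x_2,\
 \lambda^{-13}x_3),
\]
and this action preserves $X_4$. The divisor $\{s=0\}$ is $\A^3$, and $X_4$ is smooth
along it. Its complement is $U=(F\times\Gm)/\mu_{12}$, where $F=\{s=1\}$. In suitable
multiples $z_k$ of the coordinates $\sum_ji^{jk}x_j$, we have
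\[
 F=\{z_0z_1z_2z_3=z_0+z_1+z_2+z_3\}.
\]
At a singular point of $F$, every product of three of the $z_k$ would equal one. All
$z_k$ would then equal a cube root of unity $z$, and the equation would read $z=4z$.
Hence $F$ and $X_4$ are smooth. A generator of $\mu_{12}$ acts on $F$ by a scalar of
order three composed with a cyclic permutation of the $z_k$.

\begin{lemma}\label{lem:fiber}
The threefold $F$ is simply connected, and its reduced homology is $\Z[\mu_3]$, placed
in degree three. The symmetric group on the four coordinates acts on this group by
the sign character.
\end{lemma}
\begin{proof}
Write the equation as $z_3(z_0z_1z_2-1)=z_0+z_1+z_2$. Put
\[
 W=\{z_0z_1z_2=1\}\subset\A^3,\qquad C=W\cap\{z_0+z_1+z_2=0\}.
\]
The map $(z_1/z_0,z_2/z_0)$ presents $(W,C)$ as a $\mu_3$-cover of the pair formed by
$\Gm^2$ and the line $1+u+v=0$. That pair is homotopy equivalent to a two-torus with
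its one-skeleton. Hence $C$ is smooth and connected, and $H_*(W,C)$ is $\Z[\mu_3]$,
placed in degree two.

The projection $F\to\A^3$ is an isomorphism over the complement of $W$, and the
scheme-theoretic inverse image of $W$ is the smooth divisor $C\times\A^1$. Comparing
the two Gysin sequences gives $\widetilde H_n(F)\cong H_{n-1}(W,C)$. The groups
$\pi_1(F)$ and $\pi_1(\A^3)$ are both the quotient of $\pi_1(\A^3\setminus W)$ by the
normal closure of a meridian. So $F$ is simply connected.

The transposition of $z_0$ and $z_1$ commutes with $\mu_3$. It therefore acts on
$\Z[\mu_3]$ by a unit of square one, that is, by $\pm1$. It reverses the orientation of
the two-torus, so the sign is $-1$. All transpositions are conjugate, and the last
assertion follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:example}]
We start with the topology. The function $s\colon U\to\Gm$ is a fiber bundle with
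fiber $F$. By Lemma~\ref{lem:fiber}, its monodromy on $H_3(F)=\Z[t]/(t^3-1)$ is $-t$,
for a generator $t$ of $\mu_3$. Multiplication by $1+t$ on this ring is injective, with
cokernel $\Z/2$. By the Wang sequence, the reduced homology of $U$ is $\Z$ in degree one
and $\Z/2$ in degree three. Also $\pi_1(U)=\Z$, generated by a meridian of $\{s=0\}$.
Adding this copy of $\A^3$ kills the meridian and changes no other homology group. Thus
$X_4$ is simply connected and has the stated homology.

The fourfold is birational to $(F/\mu_{12})\times\Gm$. Projection from the origin makes
$F/\mu_3$ birational to $\PP^3$, on which the remaining group $\mu_4$ acts linearly.
Such a quotient is rational, and hence so is $X_4$.

Let $Z\cong\A^1$ be the curve $x_0=x_1=x_2=x_3=0$. We claim that $[\cO_Z]\ne0$ in
$K_0(X_4)$. Put $k=\C(s)$, let $F_k$ be the generic fiber of $s$, and let
$\overline F_k$ be its closure in $\PP^4_k$. The boundary is the surface
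$D=\{N_s=0\}\subset\PP^3_k$. If $D'\subset D$ is an integral subscheme, then $N_s$ has a
nontrivial zero over $k(D')$. So $\tau^4-s$ is reducible over this field, and $s$ is a
square in it. The normalization of $D'$ is therefore a scheme over $k(\sqrt s)$, and the
Euler characteristic over $k$ of its structure sheaf is even. These structure sheaves
generate $G_0(D)$ by d\'evissage. The localization sequence now shows that the Euler
characteristic on $\overline F_k$ induces a homomorphism
\[
 K_0(X_4)\longrightarrow G_0(F_k)\longrightarrow\Z/2 .
\]
The curve $Z$ meets $F_k$ in a single rational point, so $[\cO_Z]$ maps to $1$. This
proves the claim.

Since $X_4$ is affine and $[\cO_Z]$ has rank zero, we can write
$[\cO_Z]=[\mathcal E]-n[\cO]$ with $\mathcal E$ a vector bundle of rank $n\ge3$. It is not
stably trivial. In topological $K$-theory, the class of $\cO_Z$ is pulled back from the
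Thom space of the normal bundle of $Z$, which is a six-sphere. An affine fourfold has the
homotopy type of a complex of dimension at most four, so this class is zero. On such a
complex, a stably trivial complex vector bundle of rank at least three is trivial. Hence
$\mathcal E$ is topologically trivial.
\end{proof}

Theorem~\ref{thm:motive} applies to $X_4$ at every odd prime. Here \BL\ may be assumed or
avoided: away from two, the local system computed above already makes $X_4$ acyclic, and
the quotient $F/\mu_{12}$ is rational, so the only input is the one described in
Remark~\ref{rem:bloch}. Theorem~\ref{thm:example} shows that the conclusion of
Theorem~\ref{thm:main} can fail, even for topologically trivial bundles, as soon as
acyclicity fails at the single prime two.

\begin{thebibliography}{99}
\bibitem{Asok} A.~Asok, \emph{Motives of some acyclic varieties}, Homology Homotopy
Appl. \textbf{13} (2011).
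\bibitem{AHW} A.~Asok, M.~Hoyois and M.~Wendt, \emph{Affine representability results in
$\A^1$-homotopy theory, II: principal bundles and homogeneous spaces}, Geom. Topol.
\textbf{22} (2018).
\bibitem{AO} A.~Asok and P.~A.~{\O}stv{\ae}r, \emph{$\A^1$-homotopy theory and
contractible varieties: a survey}, Lecture Notes in Math. 2292, Springer, 2021;
arXiv:1903.07851.
\bibitem{BaCons} T.~Bachmann, \emph{On the conservativity of the functor assigning to a
motivic spectrum its motive}, Duke Math. J. \textbf{167} (2018).
\bibitem{BaZero} T.~Bachmann, \emph{The zeroth $\PP^1$-stable homotopy sheaf of a motivic
space}, J. Inst. Math. Jussieu \textbf{22} (2023); arXiv:2003.12021.
\bibitem{BY} T.~Bachmann and M.~Yakerson, \emph{Towards conservativity of
$\Gm$-stabilization}, Geom. Topol. \textbf{24} (2020).
\bibitem{BKL} S.~Bloch, A.~Kas and D.~Lieberman, \emph{Zero cycles on surfaces with
$p_g=0$}, Compositio Math. \textbf{33} (1976).
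\bibitem{Bredon} G.~Bredon, \emph{Introduction to compact transformation groups}, Academic
Press, 1972.
\bibitem{CD} D.-C.~Cisinski and F.~D\'eglise, \emph{Integral mixed motives in equal
characteristic}, Doc. Math., Extra vol. Merkurjev (2015), 145--194.
\bibitem{DPO} A.~Dubouloz, S.~Pauli and P.~A.~{\O}stv{\ae}r, \emph{$\A^1$-contractibility of
affine modifications}, Internat. J. Math. \textbf{30} (2019).
\bibitem{ELW} H.~Esnault, M.~Levine and O.~Wittenberg, \emph{Index of varieties over
Henselian fields and Euler characteristics of coherent sheaves}, J. Algebraic Geom.
\textbf{24} (2015).
\bibitem{GG} S.~Gorchinskiy and V.~Guletski\u{\i}, \emph{Motives and representability of
algebraic cycles on threefolds over a field}, J. Algebraic Geom. \textbf{21} (2012).
\bibitem{GPS} R.~V.~Gurjar, C.~R.~Pradeep and A.~R.~Shastri, \emph{On rationality of
logarithmic $\Q$-homology planes}, Part I (Pradeep--Shastri) and Part II, Osaka J. Math.
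\textbf{34} (1997), 429--456 and 725--743; Part III (Gurjar--Pradeep), ibid. \textbf{36}
(1999).
\bibitem{HKO} M.~Hoyois, A.~Krishna and P.~A.~{\O}stv{\ae}r, \emph{$\A^1$-contractibility of
Koras--Russell threefolds}, Algebr. Geom. \textbf{3} (2016).
\bibitem{KPR} H.~Kraft, T.~Petrie and J.~Randall, \emph{Quotient varieties}, Adv. Math.
\textbf{74} (1989).
\bibitem{LL} H.~Liu and T.~Liu, \emph{Algebraic vector bundles on cluster varieties},
arXiv:2610.12748.
\bibitem{LR} H.~Liu and B.~Roy, \emph{Vector bundles on rational topologically contractible
affine threefolds}, arXiv:2607.05444.
\bibitem{Luna} D.~Luna, \emph{Slices \'etales}, M\'em. Soc. Math. France \textbf{33} (1973).
\bibitem{MK} N.~Mohan Kumar, \emph{Stably free modules}, Amer. J. Math. \textbf{107} (1985).
\bibitem{Morel} F.~Morel, \emph{$\A^1$-algebraic topology over a field}, Lecture Notes in
Math. 2052, Springer, 2012.
\bibitem{OAI} OpenAI, \emph{Bloch's conjecture for surfaces with $p_g=0$}, preprint,
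September 2026, github.com/openai/math.
\bibitem{Springer} T.~A.~Springer, \emph{A purity result for fixed point varieties in flag
manifolds}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. \textbf{31} (1984).
\bibitem{SyedRank} T.~Syed, \emph{The cancellation of projective modules of rank $2$ with a
trivial determinant}, arXiv:1902.01130.
\bibitem{SyedCyc} T.~Syed, \emph{Motivic cohomology of cyclic coverings}, arXiv:2307.01487.
\bibitem{Voe} V.~Voevodsky, \emph{On motivic cohomology with $\Z/l$-coefficients}, Ann. of
Math. \textbf{174} (2011).
\bibitem{VSF} V.~Voevodsky, A.~Suslin and E.~Friedlander, \emph{Cycles, transfers, and
motivic homology theories}, Ann. of Math. Stud. 143, Princeton, 2000.
\bibitem{Wil} J.~Wildeshaus, \emph{On the interior motive of certain Shimura varieties: the
case of Picard surfaces}, Manuscripta Math. \textbf{148} (2015); arXiv:1411.5930.
\bibitem{Zai} M.~Zaidenberg, \emph{Exotic algebraic structures on affine spaces}, St.
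Petersburg Math. J. \textbf{11} (2000).
\end{thebibliography}
\end{document}
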